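\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Symmetry breaking with one conservation law]{Spontaneous symmetry breaking in a one-species exclusion process with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Katz--Lebowitz--Spohn exclusion process with strong nearest neighbor repulsion on a segment of $N$ sites. Particles enter on the left and leave on the right, at small rates which depend on the adjacent site. No rate depends on $N$. For an open set of rates, we prove that the system has a low density phase and a high density phase, each of which relaxes in a time of order $N$ and lasts for a time exponential in $N$. If the rates are invariant under particle-hole exchange combined with reflection, the stationary measure is exponentially close to the even mixture of the two phases, and the flipping time is asymptotically exponential. Hence a single conservation law suffices for spontaneous symmetry breaking in a one-dimensional driven lattice gas, even when all nearest neighbor jumps have positive rates.
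\end{abstract}
\maketitle

\section{Introduction}

A one-dimensional system with short range interactions and finitely many local states cannot break a symmetry in thermal equilibrium. A driven system can, and a basic problem of nonequilibrium statistical mechanics is to find what it needs in order to do so. In the known lattice gases, the phenomenon has been attributed to a second conservation law or to kinetic constraints, that is, to rates which vanish; see the review \cite{sc}. The problem treated here is whether it can occur with neither. We ask for a single species of particles on a segment, with positive local rates that do not depend on the size of the system, and we show that such an example exists.

Let us recall what is known. The first driven lattice gas of this kind is the bridge model of \cite{efgm}, in which two conserved species move in opposite directions. Its flipping time was computed in \cite{gl} in the limit of vanishing exit rate. In \cite{gsw}, symmetry breaking was proved for a variant with deterministic motion in the bulk, and the exponential law of the flipping time was observed in simulations. The two-channel model of \cite{pp} also has two conserved densities. For one species, two long-lived states were found in \cite{rps,rp}, by a domain wall argument and by simulations, after adding creation and annihilation in the bulk at rates of order $1/N$. For symmetric exclusion, several stationary profiles may appear when a nonlinear boundary dynamics is slowed down by a factor $1/N$, see \cite{lms}. In these one-species examples the rates are scaled with the system. There is also the error-correcting automaton of \cite{ga}, which needs no conservation law but has a very large local state space.

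For one conserved species with fixed rates, the accepted picture is the theory of boundary-induced phase transitions \cite{kr,ps,hkps}. Each end of the segment is described by an effective density, which is a function of its rates \cite{as,sc}, and an extremal principle then selects the current. On a line of first order transitions the two phases share the segment, separated by a domain wall which performs an unbiased random walk. The density is then spread over an interval and the relaxation time is polynomial, so that no symmetry is broken. This picture agrees with the exact solution of the totally asymmetric exclusion process \cite{dehp}, and the selection principle was proved in \cite{ba} for attractive systems with reservoirs adapted to the bulk. General local couplings are less well understood. They were considered on the half-line in \cite{so}, and it was found in \cite{dme} that they can change the shape of the phase diagram.

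In this paper we work with the model for which the extremal principle was tested in \cite{ps}, namely the one-dimensional lattice gas of Katz, Lebowitz and Spohn \cite{kls} with strong repulsion. A particle enters at the first site with rate $\alpha_0$ or $\alpha_1$, according to whether the second site is empty or occupied. In the same way, it leaves from the last site with rate $\beta_0$ or $\beta_1$. These four rates are small but fixed.

If $\alpha_0<\beta_0$ and $\beta_1<\alpha_1$, there are two phases with exponentially long lifetimes. One has low density and current close to $\alpha_0$, and the other has high density and current close to $\beta_1$. No fine tuning is involved. Thus the same boundary rates sustain two different currents, which cannot happen if the ends act as reservoirs with effective densities.

If in addition $\alpha_0=\beta_1$ and $\alpha_1=\beta_0$, the dynamics is invariant under particle-hole exchange combined with reflection. We prove that this symmetry is spontaneously broken: the stationary measure splits evenly between the two phases, there is no third one, and the time needed to pass from one to the other is asymptotically exponential. Any ratio $\alpha_1/\alpha_0>1$ is allowed.

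The mechanism is the following. In a dilute gas, particles enter at rate $\alpha_0$. Because of the repulsion, a queue at the exit has the form $\cdots010101$. It is therefore served at rate $\beta_0>\alpha_0$, and it stays short. In a dense gas, the same is true for the holes. Without repulsion the queue would be compact and would be served at rate $\beta_1$, and the effect would be lost. One may view the pairs $11$ and $00$ as two kinds of defects which move in opposite directions on an alternating background, and then the mechanism resembles the jams of the bridge model \cite{gl}. Here, however, the defects are created and annihilated everywhere in the bulk.

There are two main difficulties. First, the exit does get blocked by pairs $11$ and the entrance does switch to the rate $\alpha_1$. These events have positive frequency and unbounded duration, and they must be controlled over exponentially long times. We do this with a product of three Lyapunov functions, two of which pay for the errors made by the first one. Second, the process is neither reversible nor attractive and its stationary measure is unknown, so that other phases have to be excluded by a separate argument. We use a coupling for low densities and a change of measure for intermediate ones.

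The paper is organized in this way. Section \ref{s2} contains the model and the statements of Theorems \ref{t1} and \ref{t2}. In Section \ref{s3} we reduce them to three estimates. The Lyapunov functions are built in Section \ref{s4}, and the three estimates are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}. Two standard facts are recalled in the Appendix.

\section{Notation and Results}\label{s2}

\subsection{The model}

Configurations are elements $\eta$ of $\Omega_N=\{0,1\}^{\{1,\dots,N\}}$, and $|\eta|$ stands for the number of particles. For $2\le x\le N-2$, a particle jumps from $x$ to $x+1$ at a rate which depends on the sites $x-1,\dots,x+2$:
\begin{equation}\label{bulk}
\begin{array}{llll}
0100\to0010 & \text{at rate } 1,\qquad & 1100\to1010 & \text{at rate } 2-\eps,\\
1101\to1011 & \text{at rate } 1,\qquad & 0101\to0011 & \text{at rate } \eps.
\end{array}
\end{equation}
The jumps from $1$ to $2$ and from $N-1$ to $N$ have rate one, if the target is empty. A particle is injected at site $1$ at rate
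\begin{equation*}
\iota(\eta)=\alpha_{\eta(2)}\,(1-\eta(1)),
\end{equation*}
and a particle is extracted from site $N$ at rate $\beta_{\eta(N-1)}\,\eta(N)$.

We also allow \emph{reverse moves}, each at rate $\eps'\ge0$. These are the jumps to an empty site on the left, the removal of a particle at site $1$, and the creation of a particle at site $N$ if it is empty. For $\eps'=0$, the bulk dynamics is the particle-hole symmetric case of the model in \cite{ps}. For $\eps'>0$, every nearest neighbor exchange and every flip at the two end sites has positive rate.

Denote by $\mc L$ the generator of this process $\{\eta_t:t\ge0\}$, by $P_t$ its transition kernel, and by $\bb P_\eta$ and $\bb E_\eta$ its law and expectation when it starts from $\eta$. If $\eps$ and the boundary rates are positive, the process is irreducible, and we call $\pi_N$ its stationary measure. For $0\le x\le N$, the current $j_x(\eta)$ is the rate of the forward move across $(x,x+1)$ minus the rate of the reverse move, where $0$ and $N+1$ represent the reservoirs. Thus $\mc L\eta(x)=j_{x-1}-j_x$.

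Let $(S\eta)(x)=1-\eta(N+1-x)$. Then $S\eta_t$ is a process of the same type, with the same $\eps$ and $\eps'$, and with $(\alpha_0,\alpha_1,\beta_0,\beta_1)$ replaced by $(\beta_1,\beta_0,\alpha_1,\alpha_0)$.

\subsection{The two phases}

\begin{definition}\label{def1}
Let $K\ge2$ and $\theta>0$. The rates are said to be $(K,\theta)$-admissible if $\alpha_0,\alpha_1,\beta_0,\beta_1\in[\theta,K\theta]$ and
\begin{equation*}
\beta_0-\alpha_0\ge\frac\theta K,\qquad \alpha_1-\beta_1\ge\frac\theta K,\qquad 0<\eps\le\theta^3,\qquad 0\le\eps'\le\theta^3.
\end{equation*}
They are said to be symmetric if $\alpha_0=\beta_1$ and $\alpha_1=\beta_0$.
\end{definition}

The set of admissible rates has nonempty interior and is preserved by $S$. For $r\in(0,1/4)$, let
\begin{equation*}
\mc A^-=\{\eta:|\eta|\le rN\},\qquad \mc A^+=\{\eta:|\eta|\ge(1-r)N\},
\end{equation*}
and let $H^-$ and $H^+$ be the hitting times of these sets. We write $\|\cdot\|$ for the total variation distance.

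\begin{theorem}\label{t1}
For each $K\ge2$ there are $r\in(0,1/4)$ and $C_0,\theta_0>0$, with $C_0\theta_0<r$, for which the following holds. Fix $\theta\le\theta_0$ and $(K,\theta)$-admissible rates. Then there are $c>0$ and probability measures $\nu_N^-$, $\nu_N^+$ on $\Omega_N$ such that, for all large $N$:
\begin{itemize}
\item[(i)] $\nu_N^-[\,|\eta|>C_0\theta N\,]\le e^{-cN}$ and $\nu_N^+[\,N-|\eta|>C_0\theta N\,]\le e^{-cN}$;
\item[(ii)] for every $\eta\in\mc A^\pm$ and every $t\in[C_0N/\theta,\,2e^{rN}]$,
\begin{equation*}
\|P_t(\eta,\cdot)-\nu_N^\pm\|\le e^{-cN};
\end{equation*}
\item[(iii)] $|\nu_N^-[j_x]-\alpha_0|\le C_0\theta^2$ and $|\nu_N^+[j_x]-\beta_1|\le C_0\theta^2$, for $0\le x\le N$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t2}
In the setting of Theorem \ref{t1}, suppose that the rates are symmetric. Then $\nu_N^+$ is the image of $\nu_N^-$ under $S$ and, for some $c>0$ and all large $N$,
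\begin{equation*}
\big\|\pi_N-\tfrac12\nu_N^--\tfrac12\nu_N^+\big\|\le e^{-cN}.
\end{equation*}
Moreover, there are numbers $\Theta_N$, with $e^{rN}\le\Theta_N\le e^{C_0N}$ for large $N$, such that for every $t>0$
\begin{equation*}
\lim_{N\to\infty}\,\max_{\eta\in\mc A^\mp}\big|\,\bb P_\eta[H^\pm>t\,\Theta_N]-e^{-t}\big|=0.
\end{equation*}
\end{theorem}

\begin{remark}
The phases are not frozen. Since $j_x\le2\eta(x)$ for $x\ge1$, item (iii) shows that for small $\theta$ every site is occupied with probability at least $\theta/3$ under $\nu^-_N$. The same holds for the holes under $\nu^+_N$.
\end{remark}

\begin{remark}
We never use that the rates \eqref{bulk} preserve Ising measures. Of the forward jumps other than $0101\to0011$, we only use that their rates lie in $[1,2]$. Both theorems hold for any such choice, provided that in Theorem \ref{t2} it is invariant under $S$.
\end{remark}

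From now on $K$ is fixed. The letter $C$ denotes constants which depend only on $K$, and $\theta$ is always smaller than a threshold which depends only on $K$. The letter $c$ denotes positive constants which may depend on all the rates, and $N$ is always larger than a threshold which may also depend on them. The values of $C$ and $c$ may change from line to line.

\section{Reduction to Three Estimates}\label{s3}

The proof has three parts. The first says that a low density persists. Let
\begin{equation*}
\tau=\inf\{t\ge0:|\eta_t|>N/4\}.
\end{equation*}

\begin{proposition}\label{p1}
There are $r\in(0,1/4)$ and $C_1$, depending only on $K$, such that, with $T_N=C_1N/\theta$, for every $\eta\in\mc A^-$
\begin{align}
\bb P_\eta[\tau\le t]&\le(1+t)\,e^{-2rN}&&\text{for all }t\ge0,\label{stay}\\
\bb P_\eta[\,|\eta_t|>C_1\theta N,\ \tau>t]&\le e^{-\theta N}&&\text{for all }t\ge T_N.\label{thin}
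\end{align}
\end{proposition}

The second says that all configurations of low density lead to the same phase.

\begin{proposition}\label{p2}
Two copies of the process started in $\mc A^-$ can be coupled so that, with probability at least $1-e^{-cN}$, they have at most $N/4$ particles each up to time $T_N$ and they coincide from that time on.
\end{proposition}

The third says that intermediate densities are abandoned on a time scale much shorter than the one in \eqref{stay}.

\begin{proposition}\label{p3}
If the rates are symmetric, then for every $\eta\in\Omega_N$
\begin{equation*}
\bb E_\eta[H^-\wedge H^+]\le e^{rN/2}\qquad\text{and}\qquad\bb E_\eta[H^\pm]\le e^{CN}.
\end{equation*}
\end{proposition}

We deduce the theorems from these propositions and from Lemma \ref{lU} below. Their proofs, which occupy the next sections, do not use what follows here.

\begin{proof}[Proof of Theorem \ref{t1}]
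Let $\nu_N^-$ and $\nu_N^+$ be the laws at time $T_N$ of the process started from the empty configuration $\varnothing$ and from the full one. By applying $S$, it is enough to treat $\nu_N^-$. Item (i) follows from Proposition \ref{p1}.

Let $\eta\in\mc A^-$ and $2T_N\le t\le2e^{rN}$. Since $C_1\theta\le r$, Proposition \ref{p1} shows that $\eta_{t-T_N}\in\mc A^-$ with probability at least $1-e^{-cN}$. The Markov property and Proposition \ref{p2} give (ii).

For (iii), apply Dynkin's formula to a function $f$ between the times $2T_N$ and $2T_N+1$, starting from $\varnothing$. The total jump rate is at most $CN$, so (ii) yields
\begin{equation}\label{almost}
\big|\nu_N^-[\mc Lf]\big|\le e^{-cN}\,\|f\|_\infty.
\end{equation}
The choice $f=\eta(x)$ shows that $\nu_N^-[j_x]-\nu_N^-[j_0]$ is exponentially small, uniformly in $x$. Next take $f=\log U_{1/4}$, with $U_{1/4}$ as in Lemma \ref{lU}. By that lemma and Proposition \ref{A1}, we have $0\le f\le N+2$ and
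\begin{equation*}
\mc Lf\le3K\theta-\tfrac1{120}\,\eta(2)+e^{-N/8}+\one\{|\eta|>N/4\}.
\end{equation*}
Hence $\nu_N^-[\eta(2)]\le C\theta$, by \eqref{almost} and (i). Since $\eta(1)\le j_1+\eta(2)+\eps'$ and $j_0\le K\theta$, we also get $\nu_N^-[\eta(1)]\le C\theta$. It remains to notice that $|j_0-\alpha_0|\le K\theta\,(\eta(1)+\eta(2))+\theta^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The first assertion is clear from the definition of $\nu^\pm_N$. Let $w(\eta)=\bb P_\eta[H^-<H^+]$. By Proposition \ref{p3}, $H^-\wedge H^+\le e^{rN}$ with probability at least $1-e^{-rN/2}$. The strong Markov property and Theorem \ref{t1}(ii) then give, for every $\eta\in\Omega_N$,
\begin{equation}\label{mixture}
\big\|P_{2e^{rN}}(\eta,\cdot)-w(\eta)\,\nu_N^--(1-w(\eta))\,\nu_N^+\big\|\le e^{-cN}.
\end{equation}
The measure $\pi_N$ is invariant under $S$ and $w(S\eta)=1-w(\eta)$, so $\pi_N[w]=1/2$. Integrating \eqref{mixture} with respect to $\pi_N$ proves the claim about $\pi_N$.

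For the flipping time we follow the argument of \cite{cgov}. Let $F(t)=\bb P_\varnothing[H^+>t]$. This function is continuous, and we choose $\Theta_N$ with $F(\Theta_N)=e^{-1}$. By \eqref{stay} and Proposition \ref{p3}, $e^{2rN}/3\le\Theta_N\le e^{CN}$. On the good event of Proposition \ref{p2} the two copies hit $\mc A^+$ at the same time, so
\begin{equation}\label{same}
\big|\bb P_\eta[H^+>t]-F(t)\big|\le e^{-cN}\qquad\text{for all }\eta\in\mc A^-,\ t\ge0.
\end{equation}
By \eqref{mixture} and Theorem \ref{t1}(i), $\bb P_\varnothing[\eta_t\notin\mc A^-\cup\mc A^+]\le e^{-cN}$ for all $t\ge2e^{rN}$. With \eqref{same} and the Markov property, this gives
\begin{equation*}
|F(t+s)-F(t)F(s)|\le e^{-cN}\qquad\text{for all }t\ge2e^{rN},\ s\ge0.
\end{equation*}
As $e^{rN}/\Theta_N\to0$, it follows that $F(k\Theta_N/l)-F(\Theta_N/l)^k\to0$ for all positive integers $k,l$. Taking first $k=l$, we obtain $F(t\Theta_N)\to e^{-t}$ for rational $t>0$, and then for all $t>0$ by monotonicity. We conclude by \eqref{same} and by symmetry.
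\end{proof}

\section{Lyapunov Functions}\label{s4}

Write $n=|\eta|$ and let $X_1<\dots<X_n$ be the positions of the particles. Set
\begin{equation*}
B(\eta)=\eta(N-1)\,\eta(N),\qquad\hat\beta(\eta)=\beta_1B(\eta)+\beta_0(1-B(\eta)).
\end{equation*}
When $\eta(N)=1$, the extraction rate is $\hat\beta(\eta)$.

\subsection{Exponential sums over the particles}

\begin{definition}
A cluster is a maximal string of consecutive particles with $X_{i+1}-X_i\le2$. Its head is its rightmost particle. A head is free if it is not at site $N$.
\end{definition}

By \eqref{bulk}, a free head jumps to the right at rate at least one. For $0<2\mu<\lambda\le1$, define
\begin{equation*}
v_0=\frac1{1-e^{-\lambda}},\qquad v_i=e^{\lambda i-\mu X_i}\quad(1\le i\le n),\qquad V_{\lambda,\mu}=\sum_{i=0}^nv_i.
\end{equation*}
Such weights are familiar from the microscopic Cole--Hopf transformation of G\"artner \cite{gar}. Clearly,
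\begin{equation}\label{Vsize}
\max\{1,e^{\lambda n-\mu N}\}\le V_{\lambda,\mu}\le2v_0\,e^{\lambda n}.
\end{equation}
Let $m=1-e^{-\mu}$ and $q=1-e^{2\mu-\lambda}$. Inside a cluster we have $v_i\le(1-q)v_{i+1}$. Therefore a cluster $\mc C$ with head $h$ satisfies
\begin{equation}\label{cluster}
q\sum_{i\in\mc C}v_i\le v_h.
\end{equation}

The next two lemmas remain valid if $\iota$ is replaced by any injection rate bounded by $K\theta$. This will be used in Section \ref{s7}.

\begin{lemma}\label{lV}
The function $V=V_{\lambda,\mu}$ satisfies
\begin{equation}\label{LV}
\mc LV\le\big\{(e^\lambda-1)\,\iota+4\theta^3\big\}V-m\sum_{h\text{ free}}v_h-\hat\beta\,\eta(N)\,v_n.
\end{equation}
In particular, if $m\ge K\theta$, then
\begin{equation}\label{LV2}
\mc LV\le\big\{(e^\lambda-1)\,\iota+4\theta^3-q\hat\beta\big\}V+K\theta v_0.
\end{equation}
\end{lemma}

\begin{proof}
An injection raises all labels by one. It turns $V$ into $v_0+e^{\lambda-\mu}+e^\lambda(V-v_0)$, which is at most $e^\lambda V$ because $v_0+e^\lambda=e^\lambda v_0$. A jump of the particle $i$ to the right lowers $V$ by $mv_i$, and we keep only the jumps of free heads. An extraction lowers $V$ by $v_n$.

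Among the reverse moves, a jump of the particle $i$ to the left adds $(e^\mu-1)v_i$, a removal at site $1$ lowers $V$, and a creation at site $N$ adds $e^{\lambda(n+1)-\mu N}\le e^\lambda V$. Together they contribute at most $4\eps'V$. This proves \eqref{LV}.

If $m\ge K\theta\ge\hat\beta$, then by \eqref{cluster} the last two terms of \eqref{LV} add up to at most $-q\hat\beta\,(V-v_0)$.
\end{proof}

With $\lambda$ and $\mu$ of order one, the same sum detects the occupation of the second site.

\begin{lemma}\label{lU}
For $0<\delta\le1/4$, let $U_\delta=V_{1,(1-\delta)/2}$. Then $1\le U_\delta\le4e^n$ and
\begin{equation*}
\frac{\mc LU_\delta}{U_\delta}\le3K\theta-\frac\delta{30}\,\eta(2)+e^{-\delta N/2}+\one\big\{n>(\tfrac12-\delta)N\big\}.
\end{equation*}
\end{lemma}

\begin{proof}
Here $m\ge1/5$, $q\ge\delta/2$ and $v_0\le2$. By \eqref{cluster} and \eqref{LV},
\begin{equation*}
\mc LU_\delta\le3K\theta\,U_\delta-mq\,(U_\delta-v_0)+\eta(N)\,v_n.
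\end{equation*}
A particle at site $2$ has weight at least $e^\delta\ge1$, so $(U_\delta-v_0)/U_\delta\ge\eta(2)/3$. Finally, $\eta(N)v_n$ is bounded both by $U_\delta$ and by $e^{n-(1-\delta)N/2}$. The latter is at most $e^{-\delta N/2}$ when $n\le(\frac12-\delta)N$.
\end{proof}

\subsection{An exponential sum over the pairs}

The next function detects the event $B=1$. For $1\le y\le N-1$, let
\begin{equation*}
\omega(y)=\eta(y)+\eta(y+1)-1,\qquad g(y)=\sum_{z=y}^{N-1}\omega(z).
\end{equation*}
We say that there is a \emph{pair} at $y$ if $\omega(y)=1$. With $\kappa=\theta^{3/2}$, define
\begin{equation*}
u(y)=2^{g(y)}e^{-\kappa(N-1-y)},\qquad W=1+\sum_{y:\,\omega(y)=1}u(y).
\end{equation*}
Since $g(y)$ does not exceed the number of pairs, $1\le W\le N2^n$.

\begin{lemma}\label{lW}
If $n\le N/2$, then
\begin{equation*}
\frac{\mc LW}W\le C\theta^{3/2}-\frac\theta2\,B.
\end{equation*}
\end{lemma}

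\begin{proof}
If $y'$ is the first pair with $y'\ge y$, then $g(y)\le g(y')$, so that $u(y)\le e^{-\kappa(y'-y)}u(y')$. If there is no such pair, then $u(y)\le e^{-\kappa(N-1-y)}$. Summing over $y$,
\begin{equation}\label{sumu}
\sum_{y=1}^{N-1}u(y)\le\frac W{1-e^{-\kappa}}\le\frac{2W}\kappa.
\end{equation}
We now go through all the transitions.

\emph{Forward jumps in the bulk.} A jump from $x$ to $x+1$, with $2\le x\le N-2$, lowers $\omega(x-1)$ by one and raises $\omega(x+1)$ by one. It raises $g(x)$ and $g(x+1)$ by one and leaves the other values of $g$ unchanged. Before the jump there is no pair at $x$ or at $x+1$. Hence the pattern $0100$ leaves $W$ unchanged, and the pattern $1100$ deletes a term. The pattern $1101$ moves a pair from $x-1$ to $x+1$ and multiplies its term by $e^{2\kappa}$. The pattern $0101$, which has rate $\eps$, creates the term $2u(x+1)$. By \eqref{sumu}, these jumps contribute to $\mc LW$ at most $C(\kappa+\eps/\kappa)W\le C\theta^{3/2}W$.

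\emph{Forward moves at the left end.} An injection, or a jump from $1$ to $2$, changes no existing term and creates at most one new term, which is bounded by $2^{g(1)+1}e^{-\kappa(N-3)}$. Since $g(1)\le2n-N+1\le1$, the contribution is at most $Ce^{-\kappa N}\le\theta^{3/2}$.

\emph{Forward moves at the right end.} A jump from $N-1$ to $N$, or an extraction, lowers one value of $\omega$ and raises none, so it does not increase $W$. If $B=1$, then $u(N-1)=2$, and the extraction turns $W$ into $1+(W-3)/2\le W/2$. It has rate $\beta_1\ge\theta$, and so contributes at most $-\theta W/2$.

\emph{Reverse moves.} A jump from $x+1$ to $x$, with $2\le x\le N-2$, increases no value of $g$ and creates at most the term $u(x-1)$. The two reverse moves at the left end do not increase $W$. Each of the two at the right end turns $W$ into at most $2W+2$. By \eqref{sumu}, the total contribution is at most $C\eps'W/\kappa\le C\theta^{3/2}W$.
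\end{proof}

\section{Stability of Low Densities}\label{s5}

We fix the parameters for this section and the next one. Let $V=V_{\lambda,\mu}$, where
\begin{equation*}
e^\lambda=1+\frac1{2K^2},\qquad m=1-e^{-\mu}=3K\theta,
\end{equation*}
and set
\begin{equation*}
a=\frac{1-e^{-\lambda}}{2K},\qquad p=\frac1{8K},\qquad b=\frac{pa\theta}2,\qquad r=\frac{p\lambda}{16}.
\end{equation*}
Notice that $\lambda$, $a$, $p$ and $r$ depend only on $K$, while $\mu\le C\theta$. By Definition \ref{def1}, $e^\lambda\alpha_0-\beta_0\le-\theta/(2K)$. Since $q\ge1-e^{-\lambda}-C\theta$, we obtain
\begin{equation}\label{margin}
(e^\lambda-1)\,\alpha_0-q\beta_0\le-a\theta+C\theta^2.
\end{equation}
Let $d(\eta)=\eta(2)+B(\eta)$. We have $\iota\le\alpha_0+K\theta\,\eta(2)$ and $\hat\beta\ge\beta_0-K\theta B$, so \eqref{LV2} and \eqref{margin} give
\begin{equation}\label{driftV}
\frac{\mc LV}V\le-a\theta+C\theta^2+K\theta\,d+\frac{K\theta v_0}V.
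\end{equation}

The term $K\theta d$ has the wrong sign. To cancel it, we introduce the corrector
\begin{equation*}
R=U^{15\theta}\,W^{1/4},\qquad\text{where }U=U_{1/4}.
\end{equation*}
By Lemmas \ref{lU} and \ref{lW}, on the set $\{n\le N/4\}$,
\begin{equation}\label{corr}
15\theta\,\frac{\mc LU}U+\frac14\,\frac{\mc LW}W\le C\theta^{3/2}-\frac\theta8\,d.
\end{equation}

\begin{lemma}\label{lZ}
The function $Z=V^pR$ satisfies $e^{16rn-\mu N}\le Z\le Ne^n$. Moreover, on the set $\{n\le N/4\}$,
\begin{equation*}
\mc LZ\le-bZ+e^{C\theta N}.
\end{equation*}
\end{lemma}

\begin{proof}
The bounds on $Z$ follow from those on $V$, $U$ and $W$. The three exponents add up to less than one, so Proposition \ref{A1} applies. Since $pK=1/8$, the terms with $d$ in \eqref{driftV} and \eqref{corr} cancel, and
\begin{equation*}
\frac{\mc LZ}Z\le-2b+C\theta^{3/2}+\frac{\theta v_0}{8V}\le-\frac{3b}2+\frac{\theta v_0}{8V}.
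\end{equation*}
If $V\ge v_0/(2pa)$, the right hand side is at most $-b$. Otherwise \eqref{Vsize} gives $n\le C\theta N$, so that $Z\le e^{C\theta N}$, and the claim follows as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Let $\eta\in\mc A^-$. By Lemma \ref{lZ} and Dynkin's formula,
\begin{equation*}
e^{4rN-\mu N}\,\bb P_\eta[\tau\le t]\le\bb E_\eta[Z(\eta_{t\wedge\tau})]\le Ne^{rN}+t\,e^{C\theta N}.
\end{equation*}
For small $\theta$, this is \eqref{stay}. The same formula, applied to $e^{bt}Z(\eta_t)$, gives
\begin{equation*}
\bb E_\eta[Z(\eta_t);\,\tau>t]\le Ne^{rN-bt}+b^{-1}e^{C\theta N}.
\end{equation*}
We take $C_1\ge12/(pa)$, so that
\begin{equation}\label{bT}
b\,T_N\ge6N.
\end{equation}
For $t\ge T_N$, Markov's inequality then bounds the probability in \eqref{thin} by $\exp\{C\theta N-16rC_1\theta N\}$, where $C$ does not depend on $C_1$. It suffices to choose $C_1$ large.
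\end{proof}

\section{Uniqueness of the Low Density Phase}\label{s6}

Here we prove Proposition \ref{p2}. We run two copies $\eta_t$ and $\xi_t$ under the basic coupling \cite{li}: each move takes place in both copies at the smaller of its two rates, and in only one of them at the remaining rate. The process is not attractive, and discrepancies may multiply. We show that the region which contains them is nevertheless pushed out of the segment.

\subsection{Matched particles}

We add to the pair $(\eta,\xi)$ an integer $k$, equal to zero at time zero. In each copy the particles with labels $1,\dots,k$ are called \emph{matched} and the others \emph{unmatched}. Let $\sigma$ be the first time at which no unmatched particle is left. Before $\sigma$, let $Y$ be the leftmost site occupied by an unmatched particle of either copy. We maintain the following property:
\begin{equation}\label{inv}
X_i(\eta)=X_i(\xi)\ \text{ for }1\le i\le k,\qquad X_k\le Y-3\ \text{ if }k\ge1.
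\end{equation}
Under \eqref{inv} the copies agree to the left of $Y$. So the matched particles have the same rates in both copies and move together.

The integer $k$ is updated as follows. If $Y\ge3$, an injection occurs in both copies at once, and $k$ increases by one. If $Y\le2$, then $k=0$, and injected particles are unmatched. Particles created at site $N$ are unmatched. If a matched particle is removed at site $1$, then $k$ decreases by one. Finally, after every transition, as long as $k\ge1$ and $X_k\ge Y-2$, we decrease $k$ by one and recompute $Y$. We call this last step a \emph{demotion}.

These rules preserve \eqref{inv}, and $(\eta_t,\xi_t,k_t)$ is a Markov chain up to time $\sigma$. Its generator is again denoted by $\mc L$. The two copies coincide from time $\sigma$ on.

With the parameters of Section \ref{s5}, define $D=0$ at time $\sigma$ and, before it,
\begin{equation*}
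D=\sum_{i>k}v_i(\eta)+\sum_{i>k}v_i(\xi)+A\,v^*,\qquad v^*=e^{\lambda(k+1)-\mu Y},\qquad A=\frac{2(1-q)}q.
\end{equation*}
Here $v^*$ is the weight of the leftmost unmatched particle, and $A$ is chosen so that
\begin{equation}\label{A}
(2+A)(1-q)=A.
\end{equation}
Fix an integer $M$, independent of $N$, with $2(1-q)^M\le\theta$. Let $\mc E$ be the set of states with $Y\ge N-2M$.

\begin{lemma}\label{lD}
Before time $\sigma$,
\begin{equation*}
\frac{\mc LD}D\le-a\theta+C\theta^2+K\theta\big\{d(\eta)+d(\xi)+\one_{\mc E}\big\}.
\end{equation*}
\end{lemma}

\begin{proof}
A demotion replaces $Av^*$ by $(2+A)v_k$. Since $X_k\ge Y-2$, we have $v_k\le(1-q)v^*$. By \eqref{A}, demotions do not increase $D$, and we may ignore them.

An injection with $Y\ge3$ multiplies $D$ by $e^\lambda$. An injection with $Y\le2$, in one copy or in both, multiplies the old weights in the two sums by at most $e^\lambda$. It also replaces $Av^*\ge Ae^{\lambda-2\mu}$ by new terms whose sum is at most
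\begin{equation*}
(2+A)\,e^{\lambda-\mu}=A\,e^{2\lambda-3\mu}\le e^\lambda Av^*.
\end{equation*}
Thus injections contribute at most $(e^\lambda-1)\max\{\iota(\eta),\iota(\xi)\}D$.

Reverse moves contribute at most $C\theta^3D$. Indeed, jumps to the left multiply each term of $D$ by $e^\mu$ at rate at most $\eps'$, a removal at site $1$ does not increase $D$, and a particle created at site $N$ has weight at most $e^\lambda D$.

Forward jumps and extractions increase no term of $D$. By \eqref{inv}, the unmatched particles of each copy form a union of clusters. Among the heads of these clusters in both copies, let $G$ be the total weight of the free ones and $G'$ that of those at site $N$. Let $\bar\beta=\min\{\hat\beta(\eta),\hat\beta(\xi)\}$. As $m=3K\theta\ge3\bar\beta$, forward jumps and extractions contribute at most $-\bar\beta\,(3G+G')$.

By \eqref{cluster}, $qD\le G+G'+2v^*$. Consider the cluster of the particle with weight $v^*$. If its head is free, then $v^*\le G$. If its head is at site $N$ and $Y<N-2M$, the cluster contains more than $M$ further particles, so that $2v^*\le2(1-q)^MG'\le\theta G'$. Hence, outside $\mc E$,
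\begin{equation*}
\bar\beta\,(3G+G')\ge\frac{q\bar\beta D}{1+\theta}.
\end{equation*}
On $\mc E$ we bound the left hand side below by zero, which costs at most $K\theta D$. To conclude, use \eqref{margin} together with
\begin{equation*}
\max\{\iota(\eta),\iota(\xi)\}\le\alpha_0+K\theta\,(\eta(2)+\xi(2)),\qquad\bar\beta\ge\beta_0-K\theta\,(B(\eta)+B(\xi)).\qedhere
\end{equation*}
\end{proof}

\subsection{Coalescence}

Let $\Sigma_t$ be the time spent in $\mc E$ up to time $t\wedge\sigma$.

\begin{lemma}\label{lE}
From any initial state, the probability that $\Sigma_\infty>N$ is at most $e^{-cN}$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the sum of $N+1-X_i$ over the unmatched particles of both copies. On $\mc E$ we have $\Psi\le2(2M+1)^2$. The integer $\Psi$ decreases at rate at least $\theta$, because the rightmost particle of a copy is either a free head or ready to be extracted.

On $\mc E$ we have $Y\ge4$, so injections cause no demotion. Hence only three kinds of moves can increase $\Psi$ or decrease $Y$: a forward jump of the last matched particle, a reverse jump of an unmatched one, and a creation at site $N$. Their total rate on $\mc E$ is bounded independently of $N$.

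It follows that, from any state of $\mc E$, the time $\sigma$ occurs within one unit of time with probability at least some $p_0>0$ which does not depend on $N$. By the strong Markov property at the times $\inf\{t:\Sigma_t>l\}$, for $l=0,1,\dots$, the probability in the statement is at most $(1-p_0)^N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Let $\hat\tau$ be the first time at which one of the copies has more than $N/4$ particles, and let $\hat Z=D^pR(\eta)R(\xi)$. The exponents add up to $p+30\theta+1/2<1$. By Proposition \ref{A1}, Lemma \ref{lD} and \eqref{corr},
\begin{equation*}
\mc L\hat Z\le(-b+\one_{\mc E})\,\hat Z\qquad\text{before }\sigma\wedge\hat\tau.
\end{equation*}
Therefore $\hat Z_t\,e^{bt-\Sigma_t}$, stopped at $\sigma\wedge\hat\tau$, is a nonnegative supermartingale. Since both copies start in $\mc A^-$, we have $\hat Z_0\le e^N$. Before $\sigma$, we have $\hat Z\ge(v^*)^p\ge e^{-N}$. By \eqref{bT},
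\begin{equation*}
\bb P\big[\sigma\wedge\hat\tau>T_N,\ \Sigma_{T_N}\le N\big]\le e^{3N-bT_N}\le e^{-3N}.
\end{equation*}
The events $\{\Sigma_\infty>N\}$ and $\{\hat\tau\le T_N\}$ have exponentially small probability, by Lemma \ref{lE} and by \eqref{stay}. Outside these three events, $\sigma\le T_N<\hat\tau$.
\end{proof}

\section{Absence of Other Phases}\label{s7}

In this section the rates are symmetric, and we write $\alpha=\alpha_0=\beta_1$. Then $\hat\beta\ge\alpha$ in every configuration, so a slight reduction of the injection rate should drain the system. We show that, if at most half of the sites are occupied, this reduction has a small entropy cost. Fix
\begin{equation*}
\delta=\frac r{50K},\qquad t_1=\frac{8\delta N}\theta,\qquad t_2=\frac{2N}{\delta\theta}.
\end{equation*}

\begin{lemma}\label{lforce}
If $|\eta|\le N/2$, then $\bb P_\eta[\eta_{t_2}\in\mc A^-]\ge\frac14\,e^{-22K\delta N}$.
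\end{lemma}

\begin{proof}
Let $\tilde{\bb P}$, $\tilde{\bb E}$ and $\tilde{\mc L}$ refer to the process started from $\eta$ in which $\iota$ is replaced by
\begin{equation*}
\tilde\iota=(1-\delta)\,\alpha\,(1-\eta(1))(1-\eta(2)).
\end{equation*}

We first check that this process reaches $\mc A^-$. Let $V'=V_{\lambda',\mu}$, with $e^{\lambda'}=1+\delta/2$ and with $\mu$ as in Section \ref{s5}. For $V'$ and $\tilde\iota$, the expression in braces in \eqref{LV2} is at most
\begin{equation*}
\alpha\,(1-e^{-\lambda'})\big\{e^{\lambda'}(1-\delta)-1\big\}+C\theta^2\le-\tfrac38\,\alpha\lambda'\delta+C\theta^2\le-b',
\end{equation*}
where $b'=\lambda'\delta\theta/4$. Hence $\tilde{\bb E}[V'(\eta_t)]\le e^{-b't}V'(\eta)+C$. By \eqref{Vsize}, for every $s>0$,
\begin{equation*}
\tilde{\bb P}\big[|\eta_t|>sN\big]\le C\,e^{\mu N-\lambda'sN}\big(1+e^{\lambda'N/2-b't}\big).
\end{equation*}
Now $b't_2=\lambda'N/2$ and $b't_1=2\lambda'\delta^2N$. Since $\mu\le C\theta$, for small $\theta$ we get
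\begin{equation}\label{drain}
\tilde{\bb P}[\eta_{t_2}\in\mc A^-]\ge\tfrac12,\qquad\sup_{t\ge t_1}\,\tilde{\bb P}\big[|\eta_t|>(\tfrac12-\delta^2)N\big]\le e^{-cN}.
\end{equation}

Next we bound the time during which the second site is occupied. Apply Dynkin's formula on $[t_1,t_2]$ to $\log U_{\delta^2}$, which takes values in $[0,N+2]$. By Lemma \ref{lU}, Proposition \ref{A1} and \eqref{drain},
\begin{equation*}
\frac{\delta^2}{30}\,\tilde{\bb E}\Big[\int_{t_1}^{t_2}\eta_t(2)\,dt\Big]\le N+3+3K\theta\,t_2.
\end{equation*}
As $\delta$ depends only on $K$, the expected occupation time of the second site during $[0,t_2]$ is at most $t_1+CN$.

Finally we use Proposition \ref{A2}. The rate of entropy production vanishes if $\eta(1)=1$. It equals $\alpha_1\le K\theta$ if $\eta(1)=0$ and $\eta(2)=1$. If both sites are empty, it equals $\alpha\{(1-\delta)\log(1-\delta)+\delta\}\le K\theta\delta^2$. So the entropy of $\tilde{\bb P}$ with respect to $\bb P_\eta$ on $[0,t_2]$ is at most
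\begin{equation*}
K\theta\delta^2\,t_2+K\theta\,(t_1+CN)\le10K\delta N+C\theta N\le11K\delta N.
\end{equation*}
Together with the first inequality in \eqref{drain}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
By Lemma \ref{lforce} and by symmetry, from any configuration the process is in $\mc A^-\cup\mc A^+$ at time $t_2$ with probability at least $\frac14e^{-22K\delta N}$. The Markov property at the multiples of $t_2$ gives
\begin{equation*}
\bb E_\eta[H^-\wedge H^+]\le4\,t_2\,e^{22K\delta N}\le e^{rN/2}.
\end{equation*}

For the second bound, consider the process without injections. By \eqref{LV2}, its generator applied to $V$ is at most $-\frac12q\theta V+K\theta v_0$. At time $t_3=2\lambda N/(q\theta)$ the mean of $V$ is therefore at most $C$, whatever the initial configuration. By \eqref{Vsize}, that process is then in $\mc A^-$ with probability at least $1/2$.

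The injections of the original process can be obtained by thinning a Poisson clock of rate $K\theta$, independent of the other clocks. This clock does not ring before $t_3$ with probability $e^{-K\theta t_3}\ge e^{-CN}$. Hence $\bb E_\eta[H^-]\le2t_3\,e^{CN}$, and the bound for $H^+$ follows by symmetry.
\end{proof}

\section{Appendix}

\begin{proposition}\label{A1}
Let $L$ be the generator of a finite Markov chain, let $F_1,\dots,F_l$ be nonnegative functions, and let $p_1,\dots,p_l>0$ have sum at most one. At any state where all the $F_i$ are positive, the function $Z=\prod_iF_i^{p_i}$ satisfies
\begin{equation*}
\frac{LZ}Z\le\sum_{i=1}^lp_i\,\frac{LF_i}{F_i}.
\end{equation*}
Also, $L\log F\le LF/F$ for every positive function $F$.
\end{proposition}

\begin{proof}
For a given transition, let $y_i\ge0$ be the ratio between the new and the old value of $F_i$. The inequality between weighted geometric and arithmetic means gives $\prod_iy_i^{p_i}-1\le\sum_ip_i(y_i-1)$. Multiply by the rate and sum over the transitions. The second claim follows in the same way from $\log y\le y-1$.
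\end{proof}

\begin{proposition}\label{A2}
Let $\bb P$ and $\tilde{\bb P}$ be the laws on $[0,t]$ of two finite Markov chains with the same initial state and with rates $Q$ and $\tilde Q$, where $\tilde Q$ vanishes whenever $Q$ does. The relative entropy of $\tilde{\bb P}$ with respect to $\bb P$ is
\begin{equation*}
\mc H=\tilde{\bb E}\Big[\int_0^t\sum_{\zeta\ne\eta_s}\Big\{\tilde Q\log\frac{\tilde Q}Q-\tilde Q+Q\Big\}(\eta_s,\zeta)\,ds\Big].
\end{equation*}
Every event $E$ with $\tilde{\bb P}[E]\ge1/2$ satisfies $\bb P[E]\ge\frac14e^{-2\mc H}$.
\end{proposition}

\begin{proof}
The formula is obtained by taking the mean of the logarithm of the Radon--Nikodym derivative of one jump process with respect to the other. The last claim follows from the entropy inequality $\tilde{\bb P}[E]\,\log(1+1/\bb P[E])\le\log2+\mc H$. Both facts can be found in Appendix 1 of \cite{kl}.
\end{proof}

\end{document}
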